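\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[textwidth=14cm,hcentering]{geometry}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\title{On noncommutative cohomology theories with a K\"unneth formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\THH}{\mathrm{THH}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\Cat}{\mathrm{Cat}^{\mathrm{perf}}}
\newcommand{\Mot}{\mathrm{Mot}}
\newcommand{\Mod}{\mathrm{Mod}}
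\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Cyc}{\mathrm{CycSp}_p}
\newcommand{\CAlg}{\mathrm{CAlg}}
\newcommand{\PrL}{\mathrm{Pr}^{\mathrm L}_{\mathrm{st}}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\Lace}{\mathrm{Lace}}
\newcommand{\Sph}{\mathbb S}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\T}{\mathbf T}
\newcommand{\U}{\mathcal U}
\newcommand{\V}{\mathcal V}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Nc}{\mathcal N}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\eend}{end}
\DeclareMathOperator{\Pt}{Pt}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\colim}{colim}

\begin{document}
\maketitle

\begin{abstract}
We classify symmetric monoidal finitary localizing invariants of $k$-linear stable $\infty$-categories that are not $\A^1$-invariant. With coefficients in a field, they are all forms of Hochschild homology. In families with $p$-torsion coefficients, they are the points of the category of cyclotomic $\THH(k)$-modules, a spectral version of the syntomification of $k$. We also compute the endomorphisms of $p$-adic topological cyclic homology.
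\end{abstract}

\section*{Introduction}

The automorphisms of a cohomology theory form the loop space, at one point, of a moduli space of cohomology theories. In noncommutative geometry, where cohomology theories are localizing invariants, Ramzi \cite{Ram25} computed this loop space at topological Hochschild homology, and showed that it is governed by the circle action. The goal of this paper is to describe the moduli space itself: which other points it has, and how they fit together in families.

Fix a commutative ring spectrum $k$. A \emph{K\"unneth theory} with values in $\V\in\CAlg(\PrL)$ is a symmetric monoidal localizing invariant $F:\Cat_k\to\V$ that preserves filtered colimits. Writing $\Pt$ for mapping spaces in $\CAlg(\PrL)$, the space of K\"unneth theories is $\Pt(\Mot_k,\V)$, where $\Mot_k$ is the category of localizing motives. We call $F$ \emph{$\A^1$-invariant} if $F(k)\to F(k[x])$ is an equivalence. The basic theory that is not $\A^1$-invariant is
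$$\THH:\Mot_k\to \Hc_k:=\Mod_{\THH(k)}(\Sp^{BS^1}).$$

We call a commutative ring spectrum $R$ \emph{complete regular} if $\pi_*R$ is an even, noetherian, regular graded-local ring and $R$ is complete at its maximal ideal $\mathfrak m$. We write $\Mod_R^\wedge$ for the $\mathfrak m$-complete modules. Examples include fields, $\Z_p$, $\Q^{hS^1}$, $\TC^-(\F_p)$, $\mathrm{TP}(\F_p)$ and Lubin--Tate theories. Our first result says that with such coefficients, $\THH$ is the only alternative to homotopy invariance.

\begin{thmx}\label{thm:local}
Let $k$ be any commutative ring spectrum and let $R$ be complete regular. Composition with $\THH$ is an equivalence from $\Pt(\Hc_k,\Mod_R^\wedge)$ to the space of K\"unneth theories with values in $\Mod_R^\wedge$ that are not $\A^1$-invariant.

In particular, if $k$ is connective and $L$ is a field, a K\"unneth theory with values in $D(L)$ is either $\A^1$-invariant, or equivalent to $\HH(-\otimes_kL/L)$ for a unique ring map $\pi_0k\to L$.
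\end{thmx}

No connectivity, no linearity over $k$ and no value on any particular algebra is assumed. One consequence is a characterization in the style of Eilenberg and Steenrod: over an ordinary ring, Hochschild homology is the only $D(L)$-valued K\"unneth theory that is connective on ordinary algebras (Corollary~\ref{cor:ES}).

In families, the circle action no longer suffices. A \emph{field over $R$} is an associative $R$-algebra $\kappa$ such that $\pi_*\kappa$ is a graded division ring. We say that $R$ \emph{has enough fields} if the functors $\kappa\otimes_R-$ are jointly conservative.\footnote{This holds for ordinary noetherian rings, and for even ring spectra with regular noetherian homotopy ring. It passes from $R'$ to $R$ when base change along $R\to R'$ is conservative, so nilpotent thickenings are allowed.} A theory $F$ with values in $\Mod_R$ is \emph{nowhere $\A^1$-invariant} if there is no field $\kappa$ over $R$ for which $\kappa\otimes_RF$ is $\A^1$-invariant. Finally, let
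$$\Sc_k:=\Mod_{\THH(k)}(\Cyc)^\wedge_p$$
be the category of $p$-complete cyclotomic $\THH(k)$-modules, with no boundedness condition.

\begin{thmx}\label{thm:global}
Let $R$ have enough fields. Composition with $\THH$ identifies the space of nowhere $\A^1$-invariant K\"unneth theories $\Cat_k\to\Mod_R$ with:
\begin{enumerate}
\item $\Pt(\Hc_k,\Mod_R)$, if $R$ is rational;
\item $\Pt(\Sc_k,\Mod_R)$, if $p$ is nilpotent in $\pi_0R$ and $k$ is a commutative $\Z$-algebra.
\end{enumerate}
\end{thmx}

For $k$ a perfect field of characteristic $p$, $\Sc_k$ is the category of sheaves on the stack obtained from $\mathrm{Spf}\,\TC^-(k)$ by gluing two open subsets along the Frobenius (Example~\ref{ex:syn}). This is the spectral form of the syntomification $k^{\mathrm{Syn}}$ of Drinfeld and Bhatt--Lurie \cite{Dri,Bha}. The Frobenius gluing is thus recovered from the axioms of a noncommutative cohomology theory, which do not mention it.

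Part (2) rests on the following result, which also gives the analogue for $\TC$ of Ramzi's computation of $\eend(\THH)$.

\begin{thmx}\label{thm:TC}
Let $k$ be a commutative $\Z$-algebra. The functor $\THH:\Mot_k\to\Sc_k$ has a fully faithful right adjoint. Moreover, viewing $\TC(-;\Z_p)$ as a functor $\Cat_k\to\Sp$, multiplication induces an equivalence
$$\TC(k;\Z_p)\simeq\eend(\TC(-;\Z_p)).$$
\end{thmx}

The main new input is Theorem~\ref{thm:dich}: a K\"unneth theory whose first Goodwillie derivative vanishes is $\A^1$-invariant. This is false without the K\"unneth formula. Its proof uses a form of Cauchy's integral formula, which shows that a class on the affine line is determined by its Taylor expansion.

We do not classify the $\A^1$-invariant K\"unneth theories. We do not know whether any exists with coefficients in a field; periodic cyclic homology is not an example, as it does not preserve filtered colimits.

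\subsection*{Outline}
In Section~\ref{sec:motive} we describe the motive that represents $\THH$. In Section~\ref{sec:dich} we prove the criterion for homotopy invariance. Section~\ref{sec:local} contains the proof of Theorem~\ref{thm:local}, and Section~\ref{sec:global} those of Theorems~\ref{thm:global} and~\ref{thm:TC}. Appendix~\ref{app:descent} records two facts about descent, and Appendix~\ref{app:nil} a finiteness property of $\THH(\Z)$.

\subsection*{Relation to other work}
The computation of the cooperations of $\THH$, Proposition~\ref{prop:T}(4), is Ramzi's \cite{Ram25}, who reports that Efimov found the endomorphisms of $\THH$ independently. We combine it with Efimov's rigidity theorem \cite{Efi}. Harpaz, Nikolaus and Saunier \cite{HNS} characterize $\THH$ among invariants that are exact in a bimodule variable. Here no such variable is given, and producing one is the work of Section~\ref{sec:dich}. The operators used there are modelled on the Witt vector action on the $K$-theory of graded rings \cite{Wei}.

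In commutative geometry, Lahoti and Manam \cite{LM} prove Drinfeld's conjecture that the syntomification embeds in the moduli of ring stacks, and Li and Mondal \cite{LiMo} compute the endomorphisms of de Rham cohomology. Theorem~\ref{thm:global} is a noncommutative counterpart of the first result, with an unrelated proof. The link between cyclotomic modules and the syntomification is known \cite{Bha,Gre}, and we only use it to interpret our results. That $\TC/p$ preserves colimits of connective cyclotomic spectra is due to Clausen, Mathew and Morrow \cite{CMM}; Appendix~\ref{app:nil} proves the unbounded variant that we need.

\subsection*{Conventions}
We use $\infty$-categories throughout \cite{HA}, and ``commutative'' means $\mathbb E_\infty$.
\begin{itemize}
\item $\Map$ denotes mapping spaces, and $\map$ and $\eend$ denote mapping and endomorphism spectra.
\item $\U:\Cat_k\to\Mot_k$ is the universal finitary localizing invariant, and $K=\map(\one,-)$ \cite{BGT}. We put $\Mot=\Mot_\Sph$. Invariants over $k$ are evaluated on objects of $\Mot$ by base change, and on a ring through its perfect modules. A tilde denotes the reduced value on an augmented ring.
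\item $\Sph[x]=\Sigma^\infty_+\mathbb N$. We write $T(M)$ for the free associative algebra on a spectrum $M$, and $\Sph\oplus M$ for the trivial square-zero extension.
\item $\Cyc$ is the category of $X\in\Sp^{BS^1}$ with an equivariant map $\varphi:X\to X^{tC_p}$ \cite{NS,AN}. For $A\in\CAlg(\Cyc)$, mapping spectra between cyclotomic $A$-modules are the equalizers of $\map_A(X,X')\rightrightarrows\map_A(X,X'^{tC_p})$, where $A$ acts on $X'^{tC_p}$ through $\varphi$. The forgetful functors to $\Sp^{BS^1}$ and $\Sp$ are symmetric monoidal and conservative, and they preserve colimits. $\THH$ is a K\"unneth theory with values in $\Mod_{\THH(k)}(\Cyc)$, see \cite{NS,AMN}.
\end{itemize}

\tableofcontents

\section{The motive of $\THH$}\label{sec:motive}

In this section we translate the results of \cite{Ram25} into statements about a commutative algebra in $\Mot_k$. Efimov proves that $\Mot_k$ is rigid \cite[Theorem 1.3]{Efi}. We use two standard consequences of rigidity, see \cite[Chapter 1, \S9]{GR} and \cite{Ram24}:
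\begin{enumerate}
\item[(R1)] The functor $X\mapsto K(X\otimes-)$ is an equivalence $\Mot_k\simeq\mathrm{Fun}^{\mathrm L}(\Mot_k,\Sp)$.
\item[(R2)] If $F\in\Pt(\Mot_k,\V)$ and $c\in\V$ is compact, then the right adjoint of $F(-)\otimes c$ preserves colimits and is $\Mot_k$-linear.
\end{enumerate}

\begin{nota}
Let $\T_k\in\CAlg(\Mot_k)$ be the image of the unit under the right adjoint of $\THH:\Mot_k\to\Mod_{\THH(k)}$. Let $Q_k=\THH(k)^{S^1}\in\CAlg(\Hc_k)$ be the image of the unit under coinduction, the right adjoint of $\Hc_k\to\Mod_{\THH(k)}$. We omit $k$ when $k=\Sph$.
\end{nota}

Coinduction is a shift of induction. Hence $\Mod_{Q_k}(\Hc_k)\simeq\Mod_{\THH(k)}$. Moreover, the unit of $\Hc_k$ is the colimit of the objects $S^{2n-1}_+\otimes\one$, each of which lies in the thick subcategory generated by $Q_k$.

\begin{prop}\label{prop:T}
\begin{enumerate}
\item $\THH$ induces an equivalence $\Mod_{\T_k}(\Mot_k)\simeq\Mod_{\THH(k)}$, sending $X\otimes\T_k$ to $\THH(X)$.
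\item $\T_k$ is the base change of $\T$.
\item $\T\simeq\colim_n\Omega^{n+1}\tilde\U(\Sph\oplus\Sigma^n\Sph)$, along the assembly maps of $M\mapsto\tilde\U(\Sph\oplus M)$.
\item The map $\THH(\T_k)\to Q_k$ in $\CAlg(\Hc_k)$ adjoint to the counit is an equivalence.
\end{enumerate}
\end{prop}

\begin{proof}
(1) By (R2), the right adjoint of $\THH$ preserves colimits and satisfies the projection formula. It is conservative because $\THH(k)$ generates its modules. So \cite[Proposition 5.29]{MNN} applies. In particular, $K(X\otimes\T_k)\simeq\THH(X)$.

(2) The counit $\THH(\T)\to\Sph$ gives an algebra map from the base change of $\T$ to $\T_k$. For $C\in\Cat_k$, the functor $K(\U(C)\otimes-)$ sends it to the identity of $\THH(C)$. We conclude by (R1).

(3) Let $\Lace(C,\Sigma^n)$ be the category of objects $c\in C$ with a map $c\to\Sigma^nc$. The Dundas--McCarthy theorem, in the form \cite[Theorem 4.42]{HNS}, states that
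$$\THH(C)\simeq\colim_n\Omega^n\tilde K(\Lace(C,\Sigma^n)).$$
The thick subcategory of $\Lace(C,\Sigma^{n+1})$ generated by the objects $(c,0)$ is $C\otimes\Perf(\Sph\oplus\Sigma^n\Sph)$, cf.\ \cite[\S3]{Ras}. The transition map out of the $n$th term comes from a square with corners $\Lace(C,\Sigma^n)$, $C$, $C$ and $\Lace(C,\Sigma^{n+1})$, and both functors out of $C$ land in this subcategory. So we may replace each term by the subcategory without changing the colimit. Now apply (R1).

(4) By (2) we may take $k=\Sph$, where this is \cite[Corollary 2.4]{Ram25}. We recall the argument. By (3) and \cite[Proposition 2.1]{Ram25}, $\THH(\T)$ is equivariantly $\Sph^{S^1}$. The counit is then a split surjection $\Sph\oplus\Omega\Sph\to\Sph$, so up to sign it is the projection. The adjoint of the projection is the identity of $\Sph^{S^1}$.
\end{proof}

\section{Homotopy invariance and the K\"unneth formula}\label{sec:dich}

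Throughout this section, $F$ is a K\"unneth theory of one of two kinds. Either it has values in $\Mod_R$ and $\kappa$ is a field over $R$, or it has values in $\Mod^\wedge_R$ with $R$ complete regular and $\kappa=R/\mathfrak m$.\footnote{This is the quotient by a regular sequence generating $\mathfrak m$. It is a perfect $R$-module, and admits an associative $R$-algebra structure by \cite{Ang}. The functor $\kappa\otimes_R-$ inverts completion maps and is conservative on $\Mod_R^\wedge$.} In both cases
$$E:=\kappa\otimes_RF$$
is a finitary localizing invariant on $\Cat$, and its homotopy groups satisfy
$$E_*(X\otimes Y)\cong E_*(X)\otimes_{\kappa_*}E_*(Y).$$
Our goal is to prove:

\begin{thm}\label{thm:dich}
$\tilde E(\Sph[x])=0$ if and only if $E(\T)=0$.
\end{thm}

By a \emph{graded algebra} we mean an associative algebra in $\mathbb N$-graded spectra which is $\Sph$ in weight $0$. We write $A_{<m}$ for the quotient of $A$ by its weights $\geq m$, and $M(j)$ for a spectrum $M$ placed in weight $j$. Invariants are evaluated on the underlying ring, the sum of all weights. We put $D_m=\Sph[x]_{<m}$, with $x$ in weight $1$.

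We first show that if $E(\T)=0$, then natural operations that see only finitely many weights are locally nilpotent. This step does not use the K\"unneth formula.

\begin{lm}\label{lm:LT}
Let $j\geq1$, let $B\to B'$ be a map of graded algebras which is an equivalence in weights $<j$, and put $A=\Sph\times_{B'}B$. The square $(A,B,\Sph,B')$ factors through a square $(A,B,\Sph,C)$ of graded algebras which $\U$ sends to a pullback, and such that $C\to B'$ is an equivalence in weights $\leq j$.
\end{lm}

\begin{proof}
Land and Tamme \cite[Theorem 1.3]{LT} construct such a factorization for any pullback square of rings. The underlying spectrum of $C$ is $\Sph\otimes_AB$, with the canonical maps.

Their construction is a lax pullback of module categories, followed by the Verdier quotient by one compact object. Both steps can be performed on graded modules. They commute with forgetting the grading, because maps out of a compact object are the sum of the graded maps out of its weight shifts. So the whole diagram is graded.

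The total cofiber of $(A,B,\Sph,C)$ is $\cofib(A\to\Sph)\otimes_A\cofib(A\to B)$. The first factor lies in weights $\geq j$ and the second in weights $\geq1$. Thus in weights $\leq j$ both squares are pushouts of spectra, which proves the last claim.
\end{proof}

\begin{prop}\label{prop:nilp}
Let $m\geq1$, and let $e$ be an endomorphism of the functor $A\mapsto\tilde E(A)$ on graded algebras that factors naturally through $\tilde E(A)\to\tilde E(A_{<m})$. If $E(\T)=0$, then
$$E'(A):=\colim\big(\tilde E(A)\xrightarrow{e}\tilde E(A)\xrightarrow{e}\cdots\big)$$
vanishes for all $A$.
\end{prop}

\begin{proof}
Let $(P_j)$ be the statement that $E'$ inverts maps which are equivalences in weights $\leq j$. By hypothesis $E'(A)$ is a functor of $A_{<m}$, so $(P_{m-1})$ holds. We want $(P_0)$, which gives $E'(A)\simeq E'(\Sph)=0$. Assume $(P_j)$ for some $j\geq1$.

Apply Lemma~\ref{lm:LT} to $\Sph\to\Sph\oplus\Sigma M(j)$, for which $A=\Sph\oplus M(j)$. The assembly map factors as
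$$E'(\Sph\oplus M(j))\xrightarrow{\simeq}\Omega E'(C)\to\Omega E'(\Sph\oplus\Sigma M(j)),$$
and the second map is an equivalence by $(P_j)$. So the functor $M\mapsto E'(\Sph\oplus M(j))$ is its own first derivative. It is therefore a sequential colimit of copies of the first derivative of $M\mapsto\tilde E(\Sph\oplus M)$. That derivative is exact and finitary, and its value at $\Sph$ is $\Sigma E(\T)=0$ by Proposition~\ref{prop:T}(3). Hence $E'(\Sph\oplus M(j))=0$ for all $M$.

Next, suppose $A$ vanishes in weights $0<i<j$. The maps $A\leftarrow T(A_j(j))\to\Sph\oplus A_j(j)$ are equivalences in weights $\leq j$, so $E'(A)=0$.

Finally, for any $B$, apply Lemma~\ref{lm:LT} to $B\to B_{<j}$. The algebra $A$ is of the kind just considered, so $E'(B)\simeq E'(C)$. By $(P_j)$, $E'(C)\simeq E'(B_{<j})$. This proves $(P_{j-1})$.
\end{proof}

We now construct an operation of this type that is not nilpotent. Let $\Nc\subset\Perf(\Sph[x])$ be the thick subcategory generated by $\Sph=\Sph[x]/x$. Let $\Nc_m$ be the thick subcategory of $D_m$-modules generated by $\Sph$.

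\begin{lm}\label{lm:colim}
Restriction of scalars induces an equivalence $\colim_m\Nc_m\simeq\Nc$.
\end{lm}

\begin{proof}
It suffices to compare the endomorphisms of $\Sph$. Let $J_m=\fib(D_m\otimes_{\Sph[x]}\Sph\to\Sph)$, a graded $D_m$-module concentrated in weight $m$. The cofiber of $\eend_{D_m}(\Sph)\to\eend_{\Sph[x]}(\Sph)$ is $\map_{D_m}(J_m,\Sph)$. The map $J_{m+1}\to J_m$ of graded $D_{m+1}$-modules is null, since its source is built from free modules on generators of weight $>m$. So the colimit of the cofibers vanishes.
\end{proof}

Put $H=E_*(\Sph[x])$. It has a coproduct $\Delta$ induced by $x\mapsto x\otimes x$, with counit $\varepsilon$ induced by $x\mapsto1$.

\begin{lm}\label{lm:cauchy}
The map $H\to\prod_mE_*(D_m)$ is injective.
\end{lm}

\begin{proof}
We begin with an identity in $\Mot$. Localization gives a fiber sequence
$$\U(\Nc)\to\U(\Sph[x])\to\U(\Sph[x^{\pm1}])$$
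of $\U(\Sph[x])$-modules. Let $\partial$ be its boundary map, and let $r:\U(\Nc)\to\one$ be induced by the forgetful functor. The class of $\Sph$ vanishes in $K_0(\Sph[x])$, so there is $\omega\in K_1(\Sph[x^{\pm1}])$ with $r\partial\omega=1$. Define maps
\begin{align*}
\rho&:\U(\Sph[x])\to\U(\Nc), & g&\mapsto\partial\big(g(x^{-1})\cdot\omega\big),\\
\langle-,-\rangle&:\U(\Sph[x])\otimes\U(\Nc)\to\one, & h\otimes n&\mapsto r(h\cdot n).
\end{align*}
The map $\partial$ is linear, and the ring map $x\mapsto x\cdot x^{-1}$ is $\varepsilon$ followed by the unit. Hence
\begin{equation}\label{eq:cauchy}
\langle-,-\rangle\circ(1\otimes\rho)\circ\Delta=\pm\varepsilon.
\end{equation}

Let $H^\infty\subset H$ be the kernel of the map in the statement. On $\U(\Sph[x])\otimes\U(\Nc_m)$, the pairing is induced by $(P,N)\mapsto P\otimes_{\Sph[x]}N$, so it factors through $\U(D_m)\otimes\U(\Nc_m)$. By Lemma~\ref{lm:colim}, $H^\infty$ therefore pairs trivially with $E_*(\Nc)$.

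Let $h\in H^\infty$, and write $\Delta h=\sum_ih_i\otimes g_i$ with the $g_i$ linearly independent. The ring map $\Sph[x]\to D_m\otimes\Sph[x]$, $x\mapsto x\otimes x$, factors through $D_m$, so each $h_i$ lies in $H^\infty$. By \eqref{eq:cauchy},
$$\varepsilon(h)=\pm\sum_i\langle h_i,\rho(g_i)\rangle=0.$$
Thus $\varepsilon$ vanishes on $H^\infty$. Applying this to the $h_i$ gives $h=\sum_i\varepsilon(h_i)g_i=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dich}]
The class of $x$ splits off a copy of $\Sph$ from $\widetilde\THH(\Sph[x])$. By Proposition~\ref{prop:T}(1), $\T$ is therefore a retract of $\tilde\U(\Sph[x])\otimes\T$. So $\tilde E(\Sph[x])=0$ implies $E(\T)=0$.

Conversely, let $h\in\tilde E_*(\Sph[x])$ be nonzero and homogeneous. Write $\Delta h=\sum_ih_i\otimes g_i$, a finite sum with the $g_i$ homogeneous and linearly independent. By Lemma~\ref{lm:cauchy}, the $g_i$ remain independent in $E_*(D_m)$ for some $m$. As $\kappa$-modules are free, there is a map of left $\kappa$-modules $\chi:E(D_m)\to\kappa$ with $\chi(g_i)=\varepsilon(g_i)$ for all $i$.

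The symmetric monoidal functor that forgets the grading has right adjoint $X\mapsto X\otimes\Sph[x]$. The unit of this adjunction is a natural map of algebras $A\to A\otimes\Sph[x]$, which is graded when the target is graded by powers of $x$. For $A=\Sph[x]$ it is $x\mapsto x\otimes x$. Truncating gives a natural map $A_{<m}\to A\otimes D_m$. Let $e$ be induced by
$$E(A)\to E(A_{<m})\to E(A\otimes D_m)\simeq E(A)\otimes_\kappa E(D_m)\xrightarrow{1\otimes\chi}E(A).$$
Then $e(h)=\sum_ih_i\varepsilon(g_i)=h$. So $h$ survives in $E'(\Sph[x])$, and $E(\T)\neq0$ by Proposition~\ref{prop:nilp}.
\end{proof}

\begin{rmk}
The K\"unneth formula cannot be dropped. Consider the fiber of the trace $K/p\to\TC/p$, evaluated on $\F_p\otimes-$. It is finitary by Lemma~\ref{lm:Fp}, and it vanishes on $\T$ by the Dundas--Goodwillie--McCarthy theorem. It is not $\A^1$-invariant, since $K(\F_p[x])\simeq K(\F_p)$ while $\pi_{-1}(\TC(\F_p[x])/p)$ is infinite.
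\end{rmk}

\section{Theories over a complete local ring}\label{sec:local}

In this section we prove Theorem~\ref{thm:local}. By Theorem~\ref{thm:dich}, a theory $F$ that is not $\A^1$-invariant has $F(\T)\neq0$. Over the algebra $F(\T)$ it becomes a base change of $\THH$, and it remains to descend. We use the notion of a \emph{cover} from Appendix~\ref{app:descent}.

\begin{prop}\label{prop:descent}
For any $\V\in\CAlg(\PrL)$, composition with $\THH$ is an equivalence
$$\{y\in\Pt(\Hc_k,\V)\mid y(Q_k)\text{ is a cover}\}\simeq\{F\in\Pt(\Mot_k,\V)\mid F(\T)\text{ is a cover}\}.$$
\end{prop}

\begin{proof}
By Proposition~\ref{prop:T}, $\THH$ sends $\T_k$ to $Q_k$. The induced functor on modules is compatible with the equivalences of both sides with $\Mod_{\THH(k)}$, so it is an equivalence. Apply Lemma~\ref{lm:pairs}.
\end{proof}

\begin{proof}[Proof of the first part of Theorem~\ref{thm:local}]
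Let $\kappa=R/\mathfrak m$. Every nonzero $B\in\CAlg(\Mod_R^\wedge)$ is a cover. Indeed, $\kappa\otimes B$ is a nonzero $\kappa$-module, so it has a shift of $\kappa$ as a retract, and Lemma~\ref{lm:cover} applies with $W=\kappa$.

Since $Q_k$ generates $\Hc_k$, we have $y(Q_k)\neq0$ for every $y$. By Theorem~\ref{thm:dich}, $F(\T)\neq0$ exactly when $F$ is not $\A^1$-invariant. We conclude by Proposition~\ref{prop:descent}.
\end{proof}

Suppose that $A\in\CAlg(\Sp^{BS^1})$ is an algebra over $\Z$ with trivial action, and let $t$ be the generator of $\pi_{-2}\Z^{hS^1}$. Homotopy fixed points then identify $\Mod_A(\Sp^{BS^1})$ with $t$-complete $A^{hS^1}$-modules \cite[\S7]{MNN}. This applies to $\THH(k)$ when $k$ is an algebra over $\Q$ or $\F_p$ \cite[\S IV.4]{NS}, and gives:

\begin{cor}\label{cor:TCminus}
Let $k$ be a commutative algebra over $\Q$ or $\F_p$, and let $R$ be complete regular. The space of K\"unneth theories with values in $\Mod_R^\wedge$ that are not $\A^1$-invariant is the space of commutative ring maps $f:\TC^-(k)\to R$ with $f(t)\in\mathfrak m$. The theory attached to $f$ is the completion of $\TC^-(-)\otimes_{\TC^-(k)}R$.\qed
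\end{cor}

For the second part of Theorem~\ref{thm:local}, we need to know that the circle action cannot be twisted over a field.

\begin{lm}\label{lm:conn}
For a field $L$, the space $\Pt(\Sp^{BS^1},D(L))$ is connected.
\end{lm}

\begin{proof}
By the above with $A=L$, this space is $\Map_{\CAlg(L)}(L^{BS^1},L)$. In characteristic $0$, the algebra $L^{BS^1}$ is free on a class of degree $-2$, so we get $K(L,2)$.

In characteristic $p$, put $\Phi(X)=\Map_{\CAlg(L)}(L^X,L)$. By Mandell's theorem, $L^{K(\Z/p,n)}$ is the pushout of $L\leftarrow P\to P$, where $P$ is free on a class of degree $-n$; see \cite{Man} and \cite[\S2.2]{DAG13}. So $\Phi(K(\Z/p,3))$ is the fiber of a self-map of $K(L,3)$, and it is simply connected. The Eilenberg--Moore theorem gives fiber sequences
$$\Phi(K(\Z/p^{n+1},2))\to\Phi(K(\Z/p^n,2))\to\Phi(K(\Z/p,3)).$$
Hence the maps in the tower $\Phi(K(\Z/p^n,2))$, $n\geq0$, have connected fibers, and its limit is connected. This limit is $\Phi(BS^1)$, because $L^{BS^1}\simeq\colim_nL^{K(\Z/p^n,2)}$.
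\end{proof}

\begin{proof}[Proof of the second part of Theorem~\ref{thm:local}]
A point of $\Hc_k$ is a point $y_0$ of $\Sp^{BS^1}$ together with an algebra map $y_0(\THH(k))\to L$. By Lemma~\ref{lm:conn}, $y_0$ is equivalent to $L\otimes-$. So the theory is $\THH(-)\otimes_{\THH(k)}L$ for a ring map $\THH(k)\to L$. As $k$ is connective, this map factors through $\pi_0k$, and the theory is $\HH(-\otimes_kL/L)$.

An automorphism of $y_0$ acts trivially on spectra with trivial action, such as $\pi_0k$, and hence on $\pi_0(L\otimes\THH(k))$. So the theory determines the map $\pi_0k\to L$.
\end{proof}

\begin{cor}\label{cor:ES}
Let $k$ be an ordinary commutative ring, $L$ a field, and $F:\Cat_k\to D(L)$ a K\"unneth theory that sends ordinary commutative $k$-algebras to connective complexes. Then $F\simeq\HH(-\otimes_kL/L)$ for a unique ring map $k\to L$.
\end{cor}

\begin{proof}
Let $N=\Sph[x]\times_{\Sph\times\Sph}\Sph$, using evaluation at $0$ and $1$. Then $k\otimes N$ is the ring of the nodal cubic, so $\pi_{-1}F(N)=0$. By \cite[Theorem 1.3]{LT} there is a fiber sequence
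$$F(N)\to F(\Sph[x])\oplus F(\Sph)\to F(C),$$
where $C\to\Sph\times\Sph$ is a map of connective rings that is an isomorphism on $\pi_0$. The two idempotents define classes in $K_0(C)$, so $\pi_0F(C)\to L^2$ is onto. Hence $\pi_0F(\Sph[x])\oplus\pi_0F(\Sph)\to L^2$ is onto. If $F$ were $\A^1$-invariant, the image would be the diagonal. So Theorem~\ref{thm:local} applies.
\end{proof}

\section{Theories in families}\label{sec:global}

We now prove Theorems~\ref{thm:global} and~\ref{thm:TC}. The following lemma passes from points to families.

\begin{lm}\label{lm:kill}
Let $R$ have enough fields, and let $F:\Mot_k\to\Mod_R$ be nowhere $\A^1$-invariant. Let $W$ be a spectrum with $\kappa\otimes W\neq0$ for every field $\kappa$ over $R$. If $X\in\Mot_k$ and $\THH(X)\otimes W=0$, then $F(X)=0$.
\end{lm}

\begin{proof}
By Proposition~\ref{prop:T}, $X\otimes\T_k\otimes W=0$. For $E=\kappa\otimes_RF$ this gives
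$$E_*(X)\otimes_{\kappa_*}E_*(\T)\otimes_{\kappa_*}\kappa_*W=0.$$
The middle factor is nonzero by Theorem~\ref{thm:dich}, so $E(X)=0$ for every $\kappa$.
\end{proof}

An algebra that is nonzero at every field need not be a cover. With rational coefficients, however, we can show that $F(\T)$ is one.

\begin{proof}[Proof of (1) in Theorem~\ref{thm:global}]
Let $y\in\Pt(\Hc_k,\Mod_R)$. Since $R$ is compact, it is a retract of some $y(S^{2n-1}_+\otimes\one)$, so it lies in the thick subcategory generated by $y(Q_k)$. Thus $y(Q_k)$ is a cover, and it is nonzero at every field. By Theorem~\ref{thm:dich}, $y\circ\THH$ is nowhere $\A^1$-invariant. By Proposition~\ref{prop:descent}, it remains to show that $F(\T)$ is a cover whenever $F$ is nowhere $\A^1$-invariant.

Consider the natural map from $\tilde\U(T(M))$ to the first derivative of $M\mapsto\tilde\U(\Sph\oplus M)$. At $M=\Sph$ it is a map $\tilde\U(\Sph[x])\to\Sigma\T$. Multiplication by $2$ on $M$ induces compatible endomorphisms $\gamma$ of both sides. Let $X_0\to X_1$ be the induced map on the fibers of $\gamma-2$.

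We have $\widetilde\THH(T(M))\simeq\bigoplus_{j\geq1}\mathrm{Ind}_{C_j}^{S^1}M^{\otimes j}$ \cite[\S4]{Ram25}. By connectivity, $T(M)\to\Sph\oplus M$ induces an equivalence on first derivatives of $\THH$. So on $\THH$ our map is the projection to the summand $j=1$. Rationally, $\gamma$ acts on the $j$th summand by $2^j$. Hence $X_0\to X_1$ is a rational $\THH$-equivalence. By Lemma~\ref{lm:kill} with $W=\Q$, we get $F(X_0)\simeq F(X_1)$, which lies in the thick subcategory generated by $F(\T)$.

Evaluation at $1$ gives a map $X_0\to\one$. The class of $x$ splits it on rational $\THH$, so it is split after tensoring with $\T\otimes\Q$. By Theorem~\ref{thm:dich}, $F(X_0)\to R$ is then surjective at every field $\kappa$. Let $Z$ be its cofiber. The map $R\to Z$ is null at every $\kappa$, so $\colim_nZ^{\otimes n}=0$. By compactness some $R\to Z^{\otimes n}$ is null. Then $R$ is a retract of the fiber of this map, which is a finite extension of the objects $Z^{\otimes i}\otimes F(X_0)$. So $R$ lies in the thick ideal generated by $F(\T)$, and Lemma~\ref{lm:cover} applies.
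\end{proof}

With $p$-torsion coefficients, $F(\T)$ need not be a cover. Instead we identify the quotient of $\Mot_k$ by the motives that Lemma~\ref{lm:kill} kills. Let $V$ be the cofiber of an Adams self-map of $\Sph/p$.

\begin{proof}[Proof of Theorem~\ref{thm:TC}]
Let $\mathcal C=\Mod_{\THH(k)}(\Cyc)$, let $G$ be the right adjoint of $\THH:\Mot_k\to\mathcal C$, and let $c(X)$ be the cofiber of the counit $\THH(GX)\to X$. We must show that $c(X)/p=0$ for all $X$.

The Tate construction vanishes on coinduced objects. So they have a unique cyclotomic structure, and coinduction is also right adjoint to $\mathcal C\to\Mod_{\THH(k)}$. Hence $G(Q_k)=\T_k$, and $c(Q_k)=0$ by Proposition~\ref{prop:T}(4). Let $\mathcal L\subset\mathcal C$ be the localizing subcategory generated by $Q_k$. It contains all coinduced objects, in particular every $Q\otimes X$.

For $X\in\mathcal C$, the object $V\otimes X$ is naturally a retract of $V\otimes\THH(\Z)\otimes X$. Proposition~\ref{prop:Z} therefore shows that $V\otimes X\in\mathcal L$, and that $V^\vee\otimes\one$ is compact in $\mathcal C$. By (R2), $G(V\otimes-)$ preserves colimits, and so does $V\otimes c(-)$. The latter functor thus vanishes on $\mathcal L$, which gives $V\otimes V\otimes c(X)=0$. The underlying spectrum of $c(X)$ is a $\Z$-module, and $V\otimes\Z$ is a nonzero sum of shifts of $\F_p$. So $c(X)/p=0$, proving the first claim.

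The invariant $\TC(-;\Z_p)$ is the composite of $\THH$ with $\Gamma=\map_{\Sc_k}(\one,-)$. By the Yoneda lemma, the map in the statement is the restriction $\eend(\Gamma)\to\eend(\Gamma\circ\THH)$. By the first claim and the universal property of $\Mot_k$, restriction to $\Cat_k$ is fully faithful on colimit-preserving functors $\Sc_k\to\Sp$. The functor $V\otimes\Gamma$ is one of these, so our map is an equivalence after tensoring with $V\otimes V^\vee$. Finally, if $Y$ is a $V$-acyclic spectrum then $Y\otimes\one=0$ in $\Sc_k$. So $\Gamma$ takes $V$-local values, and both endomorphism spectra are $V$-local. Hence the map is an equivalence.
\end{proof}

\begin{proof}[Proof of (2) in Theorem~\ref{thm:global}]
By Theorem~\ref{thm:TC}, $\Pt(\Sc_k,\Mod_R)$ is the space of K\"unneth theories that vanish on all $X$ with $\THH(X)/p=0$. Every field $\kappa$ over $R$ has characteristic $p$. So by Lemma~\ref{lm:kill} with $W=\Sph/p$, every nowhere $\A^1$-invariant theory is among these.

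Conversely, let $F=y\circ\THH$ with $y\in\Pt(\Sc_k,\Mod_R)$. The telescope of the Adams map on $\one/p\in\mathcal C$ vanishes, as one sees on underlying spectra. So $\one/p$ lies in the localizing subcategory generated by $V\otimes\one$, and hence in $\mathcal L$. Since $\kappa/p\neq0$, we get $\kappa\otimes_Ry(Q_k)\neq0$ for every $\kappa$. As $y(Q_k)=F(\T)$, Theorem~\ref{thm:dich} shows that $F$ is nowhere $\A^1$-invariant.
\end{proof}

\begin{ex}\label{ex:syn}
Let $k$ be a perfect field of characteristic $p$, and put $\Lambda=\TC^-(k)$. Then $\pi_*\Lambda=W(k)[\sigma,t]/(\sigma t-p)$, and the Frobenius induces an equivalence $\Lambda[\sigma^{-1}]\simeq\Lambda[t^{-1}]$ \cite[\S6]{BMS}. In this example, localizations are $p$-completed.

An object of $\Sc_k$ is a $t$-complete $\Lambda$-module $M$ with a semilinear map $M[\sigma^{-1}]\to M[t^{-1}]$. On the other hand, a $p$-complete $\Lambda$-module $N$ amounts to its $t$-completion $M$ together with the map $N[t^{-1}]\to M[t^{-1}]$, and $N[\sigma^{-1}]\simeq M[\sigma^{-1}]$. So $\Sc_k$ is the category of $p$-complete $\Lambda$-modules $N$ with a semilinear equivalence $N[\sigma^{-1}]\simeq N[t^{-1}]$. These are the sheaves on $\mathrm{Spf}\,\Lambda$ with the open subsets $\sigma\neq0$ and $t\neq0$ identified. The same construction with the graded ring $\pi_*\Lambda$ gives $k^{\mathrm{Syn}}$ \cite{Bha}.

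Base change of $N$ along $\Lambda\to R=k^{hS^1}$ gives a K\"unneth theory with $\pi_*R=k[t]$. Its fiber at $t=0$ is Hochschild homology. Its generic fiber is $\THH[\sigma^{-1}]$, a form of Kaledin's co-periodic cyclic homology \cite{Kal}. Each fiber is a point of $\Hc_k$, as Theorem~\ref{thm:local} requires. The family is not, because its $t$-completion is negative cyclic homology, where $t$ is not nilpotent. So $\Sc_k$ cannot be replaced by $\Hc_k$ in Theorem~\ref{thm:global}(2).
\end{ex}

\appendix

\section{Descent}\label{app:descent}

We record here the two formal facts used in Section~\ref{sec:local}.

\begin{defn}
Let $\V\in\CAlg(\PrL)$. An algebra $B\in\CAlg(\V)$ is a \emph{cover} if $\V\to\Tot\Mod_{B^{\otimes\bullet+1}}(\V)$ is an equivalence.
\end{defn}

For $W=\one$ the next lemma is \cite[Proposition 3.22]{Mat}, and the proof is the same.

\begin{lm}\label{lm:cover}
Suppose that the thick ideal generated by $B$ contains a dualizable object $W$ such that $W\otimes-$ is conservative. Then $B$ is a cover.
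\end{lm}

\begin{proof}
The functor $B\otimes-$ is conservative. By the Barr--Beck--Lurie theorem, it suffices to show that it preserves the totalization of any $X^\bullet$ such that $B\otimes X^\bullet$ is split. The objects $Y$ for which $Y\otimes X^\bullet$ has a pro-constant $\Tot$-tower form a thick ideal containing $B$, and hence $W$. So $B\otimes-$ preserves the totalization of $W\otimes X^\bullet$. We conclude because $W\otimes-$ is conservative and preserves limits.
\end{proof}

\begin{lm}\label{lm:pairs}
Let $\tau:\mathcal M\to\mathcal M'$ be a map in $\CAlg(\PrL)$, and let $A\in\CAlg(\mathcal M)$ be such that $\Mod_A(\mathcal M)\to\Mod_{\tau A}(\mathcal M')$ is an equivalence. Then composition with $\tau$ identifies the space of $y\in\Pt(\mathcal M',\V)$ such that $y(\tau A)$ is a cover with the space of $F\in\Pt(\mathcal M,\V)$ such that $F(A)$ is a cover.
\end{lm}

\begin{proof}
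Consider the category of pairs $(\mathcal M,A)$, in which a morphism is a functor $f$ with an equivalence $fA\simeq A'$. It has an endofunctor $s$, sending $(\mathcal M,A)$ to $\Tot\Mod_{A^{\otimes\bullet+1}}(\mathcal M)$ with the image of $A$, and a natural map $\eta:\mathrm{id}\to s$. The hypothesis implies that $\tau$ induces equivalences on $A^{\otimes n}$-modules for all $n\geq1$, so $s(\tau)$ is an equivalence.

If $Z=(\V,B)$ with $B$ a cover, then $\eta_Z$ is an equivalence. The composite
$$\Map(Y,Z)\to\Map(sY,sZ)\xrightarrow{\eta_Y^*}\Map(Y,sZ)\simeq\Map(Y,Z)$$
is the identity, naturally in $Y$. So $\Map(\tau,Z)$ is a retract of an equivalence, hence an equivalence. The two spaces in the statement lie over the space of covers $B$, and $\Map(\tau,Z)$ is the map on fibers.
\end{proof}

\section{A finiteness property of $\THH(\Z)$}\label{app:nil}

For $X\in\Cyc$, we write $\TC(X)=\map(\one,X)$, the equalizer of $\mathrm{can}$ and $\varphi$ as maps $X^{hS^1}\to(X^{tC_p})^{hS^1}$. Call $Y\in\Cyc$ \emph{small} if
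\begin{enumerate}
\item the functor $\TC(Y\otimes-)$ preserves colimits, and
\item $Y$ lies in the localizing subcategory generated by $Q=\Sph^{S^1}$.
\end{enumerate}
Each $Q\otimes X$ is coinduced, so the subcategory in (2) is an ideal. Thus small objects form a thick ideal. The goal of this appendix is to prove:

\begin{prop}\label{prop:Z}
If $V$ is a finite $p$-torsion spectrum of type $2$, then $V\otimes\THH(\Z)$ is small.
\end{prop}

We begin in characteristic $p$.

\begin{lm}\label{lm:Fp}
$\THH(\F_p)/p$ is small.
\end{lm}

\begin{proof}
We use the following facts from \cite[\S IV.4]{NS}. We have $\pi_*\TC^-(\F_p)=\Z_p[\sigma,t]/(\sigma t-p)$, and $\varphi(\sigma)$ is a unit. If $X$ is a cyclotomic $\THH(\F_p)$-module and $M=X^{hS^1}$, then
$$X\simeq M/t,\qquad X^{tS^1}\simeq M[t^{-1}],\qquad X^{tC_p}\simeq X^{tS^1}/p.$$
Put $P=(X^{tC_p})^{hS^1}$. Since $\varphi(t)$ is a unit multiple of $p$, we also have $X^{tC_p}\simeq P/p$, and $X^{tS^1}\to P$ is an equivalence modulo $p$.

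(1) The map $\varphi:M\to P$ factors naturally through $M[\sigma^{-1}]$. Let $N=M\times_PM[\sigma^{-1}]$ be the pullback along $\mathrm{can}$ and $\varphi$. Then $\TC(X)$ is the equalizer of the two evident maps $N\to M[\sigma^{-1}]$. Modulo $p$, the spectrum $M[\sigma^{-1}]$ is $X[\sigma^{-1}]$, and the fiber of the projection $N\to M[\sigma^{-1}]$ is $\Sigma X_{hS^1}/p$. Both preserve colimits in $X$, so $\TC(X)/p$ does too.

(2) Let $X=\THH(\F_p)/p$, and form $X[\sigma^{-1}]$ in $\Hc_{\F_p}$. The class $t$ acts nilpotently on it, so it lies in the thick subcategory generated by coinduced objects. The Tate construction vanishes on that subcategory, which therefore embeds in cyclotomic modules. So $X[\sigma^{-1}]$ satisfies (2), and $X\to X[\sigma^{-1}]$ is a cyclotomic map. Its fiber $X'$ satisfies $X'[\sigma^{-1}]=0$.

Objects of $\Hc_{\F_p}$ with this last property admit no nonzero maps to any Tate construction, since $\sigma$ acts invertibly there through $\varphi$. So they too embed in cyclotomic modules, compatibly with colimits. Hence $X'\simeq\colim_nS^{2n-1}_+\otimes X'$ as a cyclotomic module, and each term is a finite extension of coinduced objects. So $X'$ satisfies (2), and hence so does $X$.
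\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:Z}]
Since $V$ is a retract of $V/p^n$ for large $n$, it suffices by Lemma~\ref{lm:Fp} to show that $Y=V\otimes\THH(\Z)$ lies in the thick ideal generated by $\THH(\F_p)$.

We use the cyclotomic $t$-structure of Antieau and Nikolaus \cite[Theorems 1 and 9]{AN}. It is left complete, and the homotopy objects of a bounded below $Y$ are the groups $\pi_i\mathrm{TR}(Y)$. Its heart consists of the derived $\mathsf V$-complete Cartier modules: abelian groups with operators $\mathsf F,\mathsf V$ such that $\mathsf{FV}=p$. Those which also satisfy $\mathsf{VF}=p$ are $\THH(\F_p)$-modules \cite[Remark 6.16]{AN}.

The spectrum $V\otimes\mathrm{TR}(\Z)$ is bounded, by \cite[Theorem G]{HW} for $\mathrm{BP}\langle0\rangle=\Z_{(p)}$. So $Y$ is a finite extension of shifts of objects $M$ of the heart, and we may assume that $pM=0$. The submodule $\mathsf VM$ and the quotient $M/\mathsf VM$ are again derived $\mathsf V$-complete. We have $\mathsf F=0$ on the first and $\mathsf V=0$ on the second. Thus both satisfy $\mathsf{VF}=0=p$, and both are $\THH(\F_p)$-modules.
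\end{proof}

\end{document}
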